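\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.3cm]{geometry}
\setenumerate[1]{label={\rm(\arabic*)}}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{clm}{Claim}
\theoremstyle{definition}
\newtheorem{deff}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Hh}{\mathbb H^2}
\newcommand{\PSL}{\widetilde{\rm PSL}_2(\R,\tau)}
\newcommand{\T}{\mathsf T}
\newcommand{\hh}{\mathfrak h}
\newcommand{\K}{\mathcal K}
\newcommand{\N}{\mathcal N}
\newcommand{\F}{\mathcal F}
\newcommand{\Lc}{\mathcal L}
\newcommand{\B}{\mathcal B}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}
\title{\bfseries Construction of minimal surfaces of every genus\\ in $\PSL$ via a degree method}
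\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that, for every $\tau$, three equally spaced vertical planes of $\PSL$ at distance less than $\ln(2+\sqrt3)$ are the ends of complete embedded minimal surfaces of finite total curvature of \emph{every} genus. Thus a single boundary at infinity, made of six vertical lines, is spanned by surfaces of infinitely many topological types. The surfaces are found by computing an integer count of the embedded minimal surfaces over a centrally symmetric ideal hexagon. An estimate of the vertical flux shows that this count does not depend on $\tau$ and changes only across explicit walls, where the surfaces break into chains. We determine it for all such hexagons and all topologies.
\end{abstract}

\section{Introduction}

The homogeneous spaces $\mathbb E(-1,\tau)$, denoted here by $\PSL$, form a one-parameter family which contains $\Hh\times\R$ at $\tau=0$. Each of them has a Riemannian submersion $\pi$ onto $\Hh$, and the preimage of a complete geodesic is a flat minimal surface, called a vertical plane. These planes are the simplest models for the ends of minimal surfaces of finite total curvature. A basic problem is to decide which topologies can be spanned by a given family of them.

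In $\Hh\times\R$, examples of genus zero with $k\ge2$ such ends are due to Pyo \cite{Py} and to Morabito and Rodr\'iguez \cite{MR}. Two ends force genus zero \cite{HNST}. Mart\'in, Mazzeo and Rodr\'iguez \cite{MMR} reached every genus by gluing, with a number of ends which is large in terms of the genus. Castro-Infantes and Manzano \cite{CM} found Alexandrov-embedded examples of genus one for all $k\geq3$. Kloeckner and Mazzeo \cite{KM} record the conjecture that three ends suffice for every genus; see \cite{CIR} for a recent list of examples.

For $\tau\ne0$ there are no mirror symmetries, and much less is known. There are the Scherk graphs of Melo \cite{Me} and their twisted versions \cite{CI}. Collin, Hauswirth and Nguyen \cite{CHN} used degree theory to span an annulus between any two vertical planes at distance less than $2\ln(1+\sqrt2)$, and obtained a surface with three ends by a half-turn. To our knowledge, all published examples of finite total curvature with $\tau\neq 0$ have genus zero.

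In this article we construct, for every $\tau$, analogues of the Costa--Hoffman--Meeks surfaces \cite{HM}. Their three asymptotic planes are prescribed in an explicit range and do not depend on the genus. We use the cylinder model $\{(x,y,z);\,x^2+y^2<4\}$, with the metric
\[
\Lambda^2(dx^2+dy^2)+\bigl(\tau\Lambda(y\,dx-x\,dy)+dz\bigr)^2,\qquad \Lambda=\frac4{4-x^2-y^2}.
\]
Let $O$ be the origin of $\Hh$, let $Z=\pi^{-1}(O)$, and let $\sigma(x,y,z)=(-x,-y,z)$ be the half-turn about $Z$.

\begin{deff}
Let $\alpha_0,\alpha_1,\alpha_2$ be positive with sum $\pi$. We denote by $\Pi\subset\Hh$ the closed ideal hexagon with consecutive vertices $p_0,\dots,p_5$ such that the angle $p_{i+1}Op_{i+2}$ equals $\alpha_i$. Vertices are indexed modulo $6$ and angles modulo $3$. For $i=0,1,2$, let $M_i$ be the union of the three disjoint vertical planes over the diagonal $p_ip_{i+3}$ and over the sides $p_{i+1}p_{i+2}$ and $p_{i+4}p_{i+5}$.
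\end{deff}

Our main result is the following.

\begin{thm}\label{main}
Let $\tau\in\R$.
\begin{description}
\item[a)] If $\alpha_0>\max(\alpha_1,\alpha_2)$, then for every $g\ge0$ there is a connected, properly embedded minimal surface in $\PSL$ of genus $g$ with exactly three ends. The ends are normal graphs over the three planes of $M_0$ and converge to them exponentially. The surface contains $Z$ and has finite total curvature $-4\pi(g+2)$.
\item[b)] If $\alpha_0<\alpha_1=\alpha_2$, there is a connected, properly embedded minimal surface of genus one with one end and finite total curvature $-8\pi$. It is asymptotic to $M_1$ as $z\to-\infty$ and to $M_2$ as $z\to+\infty$.
\end{description}
\end{thm}

\begin{cor}\label{equal}
Let three geodesics of $\Hh$ have a common perpendicular, and let consecutive ones be at the same distance $d$, with $0<d<\ln(2+\sqrt3)$. For every $\tau$, the vertical planes over them are the ends of complete embedded minimal surfaces of finite total curvature of every genus.
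\end{cor}

For $g=0$ these surfaces have the shape of the three-ended example of \cite{CHN}. Part b) concerns a question of Hauswirth, Menezes and Rodr\'iguez \cite{HMR}, who asked for a one-ended torus of finite total curvature. They also asked how the space of surfaces depends on the polygon at infinity. The main step of our proof answers this, at the level of degree, for symmetric surfaces over $\Pi$.

Write $\lambda=(\alpha_0,\alpha_1,\alpha_2,\tau)$. We consider embedded $\sigma$-invariant minimal surfaces of Euler characteristic $3-2n$ which tend to $M_i$ as $z\to-\infty$ and to $M_j$ as $z\to+\infty$. They can exist only if $\alpha_i=\alpha_j$. In that case we define their signed number $D^n_{ij}(\lambda)\in\mathbb Z$, modulo vertical translations.

\begin{thm}\label{count}
Let $n\ge1$ and $\alpha_i=\alpha_j$. Then $(-1)^{n-1}D^n_{ij}(\lambda)$ is the number of sequences $i=i_0,i_1,\dots,i_n=j$ in $\{0,1,2\}$ whose consecutive terms are distinct and which satisfy $\alpha_{i_a}<\alpha_i$ for $0<a<n$.
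\end{thm}

The hypothesis of Theorem \ref{main}-a) is therefore exactly the condition under which the count is nonzero in positive genus. We do not claim non-existence when the count vanishes, nor any uniqueness.

The degree is modelled on that of White \cite{W1,W4}, which Hoffman, Traizet and White \cite{HTW} used to construct helicoids of every genus. The description of limits by broken chains is borrowed from Morse--Floer theory. As in \cite{CHN}, we follow the topology by means of the points where the height function is critical. Chains of Euclidean Scherk surfaces appear in \cite{CL}. The key fact here is that consecutive pieces of a chain always attract each other. The contribution of the middle plane has no sign, but it is smaller than that of the two outer planes.

Section 2 describes the surfaces that we count. In Section 3 we prove the attraction estimate and deduce compactness. In Section 4 we define the degree, compute it for the regular hexagon, and find how it changes nearby. The theorems are proved in Section 5.

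\section{Minimal surfaces over an ideal hexagon}

We write $\xi=\partial_z$ for the unit vertical Killing field, $\T_h$ for the vertical translation by $h$, and $r(p)=\dist_{\Hh}(\pi(p),O)$. On a surface with unit normal $N$ we set $\nu=\langle N,\xi\rangle$. The slices $\{z=c\}$ are minimal. Unless they refer to a particular surface, constants are uniform for $\lambda$ in a compact set.

\subsection{Graphs over vertical planes}

A vertical plane is the set $\{u=0\}$ in Fermi coordinates $(s,t,u)$, in which $\partial_t=\xi$ and the metric is
\[
du^2+\cosh^2u\,ds^2+(dt\pm2\tau\sinh u\,ds)^2 .
\]
On the planes of $M_i$ we take $s=0$ and $t=z$ along the fibre nearest to $Z$. Then $t-z$ is a bounded function of $s$ on the plane, and its derivative tends to $0$ at infinity. Over a side of $\Pi$ we take $u>0$ towards $\Pi$. Over a diagonal, $\sigma$ acts by $(s,t,u)\mapsto(-s,t,-u)$.

Let $|w|_k$ be the pointwise sum of the absolute values of $w$ and of its derivatives up to order $k$. The area element of the graph $u=w(s,t)$ is
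\begin{equation}\label{lag}
\Lc=\sqrt{(1+w_t^2)\cosh^2w+(w_s\mp2\tau w_t\sinh w)^2}=1+\tfrac12(w^2+w_s^2+w_t^2)+O(|w|_1^3).
\end{equation}
We call the graph \emph{small} if $|w|_2\le\epsilon_0$. A small minimal graph satisfies
\begin{equation}\label{mse}
\Delta w-w=O(|w|_1|w|_2).
\end{equation}
It also solves a homogeneous linear equation whose coefficients are $O(\epsilon_0)$-close to those of $\Delta-1$. We fix $\epsilon_0$ so small that this linear equation has three properties.
\begin{enumerate}
\item The maximum principle holds for bounded solutions on every domain.
\item The functions $e^{\pm s/4}$ and $e^{\pm s/4}e^{\pm3t/4}$ are supersolutions.
\item The function $v_0=e^{-5t/4}\cos^2(s/2)$ is a subsolution.
\end{enumerate}
The last is possible because $\Delta v_0-v_0\ge e^{-5t/4}/16$.

By (1) and (2), a small solution on a half-plane $\{s\ge s_0\}$ is $O(e^{-s/4})$. A small solution on $\R\times[-1,h+1]$, with $h\le\infty$ and $|w|\le Ce^{-|s|/4}$, satisfies
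\begin{equation}\label{decay}
|w|_k\le C_k\,e^{-|s|/4}\bigl(e^{-3t/4}+e^{-3(h-t)/4}\bigr)\qquad(0\le t\le h),
\end{equation}
by the same barriers and interior estimates.

\begin{lem}\label{hull}
Let $S$ be a properly embedded minimal surface with bounded curvature and uniform local area bounds, whose boundary is empty or equal to $Z$. Then $\pi(S)$ lies in the convex hull of $\pi(\partial S)$ and of the points at infinity of $\pi(S)$.
\end{lem}

\begin{proof}
Otherwise some geodesic cuts off a nonempty compact part of $\overline{\pi(S)}$ from this hull. Move it away from the hull until its last contact with $\overline{\pi(S)}$. A limit of vertical translates of $S$ touches the corresponding vertical plane from one side, and so contains it. This is impossible, since the contact set in $\Hh$ is compact.
\end{proof}

\subsection{Connections}

\begin{deff}
A \emph{connection} from $M_i$ to $M_j$ is a properly embedded, $\sigma$-invariant minimal surface $\Sigma\subset\Pi\times\R$ without boundary such that $\T_{-h}\Sigma$ converges to $M_i$ as $h\to-\infty$ and to $M_j$ as $h\to+\infty$. The convergence is smooth on compact sets and has multiplicity one. The connections $M_0,M_1,M_2$ are called \emph{trivial}.
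\end{deff}

We use the following result of White \cite[Theorem 1.5 and the Constancy Theorem]{W2}. Suppose that minimal surfaces, properly embedded in an open set with smoothly converging metrics, converge as sets to a subset of a connected properly embedded surface $P$. Then the limit set is empty or equal to $P$. If the convergence has multiplicity one near one point, then it is smooth and has multiplicity one everywhere.

\begin{lem}\label{thin}
Let $\Sigma$ be a connection to $M_j$. Let $\B=\{|s|<2,\,|u|<1\}$ in any Fermi coordinates, and suppose that $(\Pi\times\R)\cap\B\subset\{|u|\le\epsilon\}$, where $\epsilon$ is small enough in terms of $\tau$.
\begin{enumerate}
\item If $M_j$ misses $\B$, then $\Sigma$ misses $\B\cap\{|s|<1\}$.
\item If $M_j\cap\B$ is a single strip, then $\Sigma\cap\B\cap\{|s|<1\}$ is a single graph, and $|w|_k\le C_k\epsilon$ for $|s|\le1/2$.
\end{enumerate}
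\end{lem}

\begin{proof}
Say that $h$ is good if $\Sigma\cap\B\cap\{|s|<1,\,|t-h|<1\}$ is empty in case (1), or is a single graph of slope at most $1$ in case (2). All large $h$ are good. If $\epsilon$ is small and $h$ is good, then $h-1$ is good. Indeed, counterexamples with $\epsilon\to0$, translated so that $h=0$, would contradict White's theorem in $\B\cap\{|t|<3\}$. So every $h$ is good, and interior estimates give the bounds.
\end{proof}

For $R_0$ large, $(\Pi\times\R)\cap\{r\ge R_0\}$ has six components, which we call \emph{cusps}. Each contains part of exactly one plane of each $M_l$, and has width $O(e^{-r})$. By Lemma \ref{thin}, a connection meets each cusp in a single graph over any of these three planes, with
\begin{equation}\label{cusp}
|w|_k\le C_ke^{-r}.
\end{equation}
Here $R_0$ and $C_k$ do not depend on the connection. It follows that, for $|z|$ large, $\Sigma$ consists of three small graphs over $M_i$ or $M_j$, which decay as in \eqref{decay}. In particular $\Sigma$ has finite topology, bounded geometry and a uniform tubular neighborhood. Its Gauss curvature and the function $\nu$ decay exponentially.

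The graph over the diagonal is odd in $s$, so $\Sigma$ contains a part of $Z$. By analyticity it contains all of $Z$.

The critical points of $z|_\Sigma$ are tangencies between two minimal surfaces. They are isolated saddles, and we give multiplicity $k$ to a saddle whose level set has $2k+2$ half-branches. There are none in the cusps, none for $|z|$ large and none on $Z$. So $\sigma$ pairs them off, and we denote their total multiplicity by $2n(\Sigma)$. We call $(i,j,n)$ the \emph{type} of $\Sigma$.

\begin{prop}\label{top}
A connection $\Sigma$ of type $(i,j,n)$ has Euler characteristic $3-2n$ and total curvature $-4\pi n$. It is trivial if and only if $n=0$. If $n\ge1$, then:
\begin{enumerate}
\item $\Sigma$ is connected and lies over the interior of $\Pi$;
\item if $i=j$, it has three ends and genus $n-2$;
\item if $i\ne j$, it has one end and genus $n-1$.
\end{enumerate}
\end{prop}

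\begin{proof}
The function $z$ has no critical points on the six curves $\Sigma\cap\{r=R\}$, for $R>R_0$. For $h\ll0$, the set $\Sigma\cap\{r\le R,\,z\le h\}$ has three contractible components. When $h$ crosses a saddle of multiplicity $k$, the Euler characteristic drops by $k$. Hence $\chi(\Sigma)=3-2n$.

The boundary of $\Sigma\cap\{r\le R,\,|z|\le R\}$ has twelve corners. As $R\to\infty$, their angles tend to $\pi/2$ and the integral of the geodesic curvature tends to $0$. The Gauss--Bonnet formula gives total curvature $2\pi\chi-6\pi=-4\pi n$.

The planes of $M_j$ group the cusps into three pairs, and each component of $\Sigma$ meets a union of pairs. By Lemma \ref{hull}, it meets at least one pair, and it is a plane if it meets only one. If $n=0$, then $z$ is a trivial fibration on $\Sigma\cap\{r\le R\}$, so each component meets at most two cusps and $\Sigma$ is trivial.

If $\Sigma$ touches the plane over a side of $\Pi$, it contains this plane and its image under $\sigma$. The rest meets only two cusps, so $\Sigma$ is trivial. If $\Sigma$ is disconnected, some component is a plane of $M_j$. Should this be the diagonal plane, it separates the other two pairs of cusps. So again $\Sigma$ is trivial. This proves (1).

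The ends correspond to the cycles formed alternately by the geodesics of $M_i$ and of $M_j$. There are three cycles if $i=j$ and one otherwise. This gives (2) and (3).
\end{proof}

\subsection{The vertical flux}

In this subsection we also allow surfaces which are minimal only outside a compact set. We require them to be small graphs in the cusps, and small graphs over $M_i$ and $M_j$ for $|z|$ large. The barriers above give the same type of exponential decay. With $\eta$ the upward conormal, set
\[
\F(h)=\lim_{R\to\infty}\Bigl(\int_{\Sigma\cap\{z=h,\ r\le R\}}\langle\xi,\eta\rangle-6R\Bigr).
\]
On a graph the flux form is $(\Lc-w_t\Lc_{w_t})\,ds+w_t\Lc_{w_s}\,dt=ds+O(|w|_1^2)$. So the limit exists, and no flux escapes through the cusps. Let $\vec H$ be the trace of the vector-valued second fundamental form. Since $\xi$ is Killing,
\begin{equation}\label{jump}
\F(h')-\F(h)=\int_{\Sigma\cap\{h\le z\le h'\}}\langle\vec H,\xi\rangle .
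\end{equation}
A side subtending the angle $\alpha_l$ is at a distance $d$ from $O$ with $\cosh d=1/\sin(\alpha_l/2)$. Its length inside $\{r\le R\}$ is $2R-2\ln\cosh d+o(1)$. Hence the flux of $M_l$ is
\[
L_l=4\ln\sin(\alpha_l/2),
\]
an increasing function of $\alpha_l$ which does not involve $\tau$. Where $\Sigma$ consists of three small minimal graphs over long strips of $M_l$, we have
\begin{equation}\label{excess}
\F=L_l+E,\qquad E=\sum e(w),\qquad e(w)=\int_\R\Bigl(\tfrac12(w^2+w_s^2-w_t^2)+O(|w|_1^3)\Bigr)ds .
\end{equation}
The sum runs over the three graphs, and $e(w)$ may be computed on any line $t=$ const. We call $E$ the \emph{excess}. Letting $z\to\pm\infty$, we see that a connection from $M_i$ to $M_j$ has $\F\equiv L_i=L_j$. Therefore $\alpha_i=\alpha_j$.

\section{Flux estimate and compactness}

\subsection{The excess of a long strip}

\begin{prop}\label{attract}
Let $h_k\to\infty$ and $\lambda_k\to\lambda$. For each $k$, consider a $\sigma$-invariant union of three small minimal graphs over the strips $\R\times[-1,h_k+1]$ of $M_l$, with $|w|\le Ce^{-|s|/4}$. Let $E_k$ be its excess and let $w_k$ be the function over one of the sides. Suppose that $w_k(s,t)$ and $w_k(s,h_k-t)$ converge locally to positive functions on $\R\times[0,\infty)$. Then $\sqrt{h_k}\,e^{h_k}E_k$ has a finite positive limit.
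\end{prop}

\begin{proof}
We drop the index $k$ and let $w$ be any of the three functions. Let $\vartheta(t)$ be a cutoff supported in $(0,h)$, equal to $1$ on $[1,h-1]$, and of fixed shape near both ends. Put $f=(1-\Delta)(\vartheta w)$. By \eqref{mse} and \eqref{decay},
\begin{equation}\label{source}
|f|\le Ce^{-|s|/4}\bigl(e^{-3t/2}+e^{-3(h-t)/2}\bigr).
\end{equation}
Take the Fourier transform in $s$, with dual variable $\zeta$, and set $\omega=\sqrt{1+\zeta^2}$. Then
\begin{equation}\label{green}
\widehat{\vartheta w}(\zeta,t)=\frac1{2\omega}\int e^{-\omega|t-t'|}\hat f(\zeta,t')\,dt' .
\end{equation}
At $t=h/2$ this gives $\hat w=(A+B)e^{-\omega h/2}$ and $\hat w_t=-\omega(A-B)e^{-\omega h/2}$, where
\[
A(\zeta)=\frac1{2\omega}\int_0^{h/2}e^{\omega t}\hat f(\zeta,t)\,dt,\qquad
B(\zeta)=\frac1{2\omega}\int_0^{h/2}e^{\omega t}\hat f(\zeta,h-t)\,dt .
\]
We evaluate \eqref{excess} at $t=h/2$. Plancherel's formula, with \eqref{decay} for the cubic term, yields
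\[
e(w)=\frac1\pi\int_\R\omega^2e^{-\omega h}\operatorname{Re}(A\bar B)\,d\zeta+O(e^{-9h/8}).
\]
For $\omega\ge5/4$, we use $e^{-3t/2}\le e^{-9t/8}$ in \eqref{source} and get $(|A|+|B|)e^{-\omega h/2}\le C\omega^{-2}e^{-9h/16}$. This range contributes $O(e^{-9h/8})$. For $\omega\le5/4$, the functions $A$, $B$ and their derivatives are bounded independently of $h$. Laplace's method gives
\begin{equation}\label{laplace}
e(w)=\sqrt{\frac2{\pi h}}\;e^{-h}\bigl(A(0)B(0)+o(1)\bigr).
\end{equation}

Over the diagonal, $w$ and $f$ are odd in $s$. So $A(0)=B(0)=0$.

Over a side, let $w_\infty>0$ and $f_\infty$ be the limits of $w$ and $f$. By dominated convergence, $A(0)$ tends to $a=\frac12\int_0^\infty e^t\hat f_\infty(0,t)\,dt$. From \eqref{source} and \eqref{green},
\[
\int_\R w_\infty(s,t)\,ds=ae^{-t}+O(e^{-3t/2}).
\]
On the other hand, the maximum principle on $[-\pi,\pi]\times[0,\infty)$ gives $w_\infty\ge c\,v_0$ there, for some $c>0$. The integral is thus at least $c\,e^{-5t/4}$, and this forces $a>0$. In the same way $B(0)$ has a positive limit. The two sides are exchanged by $\sigma$, so summing \eqref{laplace} proves the proposition.
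\end{proof}

\subsection{The convergence of a sequence of connections}

\begin{lem}\label{local}
Let $\Sigma_k$ be connections of a fixed type, with parameters $\lambda_k\to\lambda$. Then a subsequence converges smoothly on compact sets, with multiplicity one, to a properly embedded minimal surface. The $\Sigma_k$ have uniform curvature bounds and uniform local area bounds.
\end{lem}

\begin{proof}
Let $f=\cosh(cr)$ with $c>|\tau|$. In the frame formed by the radial direction, the horizontal angular direction and $\xi$, its Hessian is
\[
(f'')\oplus\begin{pmatrix}f'\coth r&\pm\tau f'\\ \pm\tau f'&0\end{pmatrix}.
\]
The second block has positive trace, and its eigenvalues are at least $-|\tau|f'>-f''$. So the trace of the Hessian on every $2$-plane is positive.

Let $\vartheta(r)$ equal $1$ for $r\le R_0$ and $0$ for $r\ge R_0+1$. The first variation formula for $\vartheta\,e^{-\epsilon|z-h|}\nabla f$, with $\epsilon$ small and fixed, gives
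\begin{equation}\label{area}
\int_{\Sigma_k\cap\{r\le R_0\}}e^{-\epsilon|z-h|}\le C\int_{\Sigma_k\cap\{R_0<r<R_0+1\}}e^{-\epsilon|z-h|}.
\end{equation}
By \eqref{cusp}, the right side is bounded independently of $k$ and $h$. The genus is bounded by Proposition \ref{top}.

Embedded minimal surfaces with locally bounded area and genus subconverge to a smooth, properly embedded minimal surface. The convergence is smooth along each component of multiplicity one \cite{W3}. Inequality \eqref{area} also holds for each component of the limit, so each component enters a cusp. There the multiplicity is one by \eqref{cusp}. Applying this conclusion to arbitrary vertical translates gives the curvature bound.
\end{proof}

A \emph{chain} of type $(i,j,n)$ is a list of indices $i=i_0,i_1,\dots,i_m=j$ together with positive integers $n_1,\dots,n_m$ of sum $n$. Consecutive indices may be equal.

\begin{prop}\label{break}
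Let $\Sigma_k$ be connections of type $(i,j,n)$, $n\ge1$, with parameters $\lambda_k\to\lambda$. After passing to a subsequence, there are a chain of this type and heights $h_k^1<\dots<h_k^m$, with $h_k^{a+1}-h_k^a\to\infty$, for which the following hold.
\begin{enumerate}
\item $\T_{-h_k^a}\Sigma_k$ converges to a connection $S_a$ of type $(i_{a-1},i_a,n_a)$.
\item Put $h_k^0=-\infty$ and $h_k^{m+1}=+\infty$. For every $\epsilon>0$ there is $T$ such that, for $k$ large, the part of $\Sigma_k$ in $\{h_k^a+T\le z\le h_k^{a+1}-T\}$ is a graph over $M_{i_a}$ with $|w|_3\le\epsilon$.
\item For $0<a<m$ we have $\alpha_{i_a}<\alpha_i$ at $\lambda_k$ for $k$ large, and $\alpha_{i_a}=\alpha_i$ at $\lambda$.
\end{enumerate}
\end{prop}

\begin{proof}
After passing to a subsequence, the critical values of $z|_{\Sigma_k}$ form $m$ groups of bounded diameter whose mutual distances diverge. Choose $h^a_k$ in the $a$-th group, and let $2n_a$ be the total multiplicity of that group.

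Suppose that $|h_k-h^a_k|\to\infty$ for all $a$, and let $S$ be a limit of $\T_{-h_k}\Sigma_k$. A saddle has nonzero index and persists under smooth convergence, so $z|_S$ has no critical point. Thus $z$ is a trivial fibration on $S\cap\{r\le R_0+1\}$, and each component meets at most two cusps. By Lemma \ref{hull}, $S$ consists of three disjoint planes joining the vertices in pairs. There are five such configurations. The two which use only sides are exchanged by $\sigma$, so $S$ is one of the $M_l$.

Together with \eqref{cusp}, this shows that far from the heights $h_k^a$ the surface $\Sigma_k$ is uniformly close to some $M_l$. By continuity, $l$ is constant on each interval between the groups. This gives (2). It also gives (1), because the total multiplicity of the saddles is preserved in the limit.

By Proposition \ref{top}, the $S_a$ lie over the interior of $\Pi$. So Proposition \ref{attract} applies between $h_k^a$ and $h_k^{a+1}$. The excess there equals $L_i-L_{i_a}$, evaluated at $\lambda_k$. It is positive and tends to zero, which is (3).
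\end{proof}

Call a compact smooth path of parameters \emph{admissible} for $(i,j)$ if $\alpha_i=\alpha_j$ along it and if, for each $l$, the inequality $\alpha_l<\alpha_i$ holds either everywhere or nowhere on it. Constant paths with $\alpha_i=\alpha_j$ are admissible. On an admissible path, (3) forces $m=1$. We obtain:

\begin{cor}\label{compact}
Along an admissible path, the connections of type $(i,j,n)$ form a compact set modulo vertical translations, for uniform $C^3$ convergence of normal graphs.
\end{cor}

\section{The degree}

\subsection{Definition and invariance}\label{defdeg}

Let $\Sigma$ be a connection from $M_i$ to $M_j$. Let $X^k$ be the closure in $C^{k,1/2}$ of the smooth, compactly supported, $\sigma$-invariant normal fields on $\Sigma$. The graphs of small elements of $X^2$ form a chart of surfaces near $\Sigma$.

To vary $\lambda$, we identify neighborhoods of nearby hexagons by diffeomorphisms which commute with $\sigma$ and match the geodesics of $M_i\cup M_j$. We leave $z$ unchanged. Near each vertex we use a rotation about $O$ composed with an isometry fixing that vertex. This is possible since at most two of these geodesics end there. The pulled-back metrics depend smoothly on $\lambda$ in the uniform $C^k$ norms, and the mean curvature is a smooth map into $X^0$.

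We consider equations of the form
\begin{equation}\label{general}
\vec H=\sum_{q=1}^{q_0}c_q(\Sigma)\,\bigl(\T_{b_q(\Sigma)}Y_q\bigr)^\perp .
\end{equation}
Here the $Y_q$ are smooth, compactly supported, $\sigma$-invariant vector fields, and $b_q$, $c_q$ are real functions which are smooth in the charts. The Jacobi operator $J=\Delta+|A|^2+\Ric(N,N)$ tends to $\Delta-1$ at infinity. So the linearization of \eqref{general} at a solution is $\Delta-1+B$. Here $B$ is the sum of an operator of finite rank and a first order operator whose coefficients vanish at infinity.

The operator $G=(\Delta-1)^{-1}:X^0\to X^2$ is an isomorphism, and $GB$ is compact. A solution is \emph{nondegenerate} if $I+GB$ is invertible. Its \emph{sign} is then the Leray--Schauder index of $I+GB$.

Let $\K$ be a compact and relatively open set of solutions. Its degree is defined as in \cite{W1,RS}. Add finitely many terms to \eqref{general}, with constant coefficients $y$, so that the linearization in $(\Sigma,y)$ is onto along $\K$. The solutions $(\Sigma,y)$ near $\K\times\{0\}$ then form a manifold of the same dimension as the space of $y$. After shrinking, its projection to a small ball of values of $y$ is proper. In each chart, the signs are those of the Jacobian of a finite dimensional Lyapunov--Schmidt reduction, up to a common factor. So they orient this manifold.

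The \emph{degree} of $\K$ is the Brouwer degree of the projection. It is the signed number of solutions for a small regular value $y$. Two sets of added terms are compared by using both at once, and parameters of the equation are treated like $y$. Hence the degree does not depend on the choices. It is additive, and it is constant along homotopies on which the solution set is compact and relatively open.

We must remove the vertical translations. Consider a family of nontrivial connections which is compact modulo translations. Then $\int\nu^2$ is bounded below, and $\nu$ decays uniformly. Let $\psi\ge0$ be a $\sigma$-invariant cutoff, with bounded gradient, equal to $1$ on a very large compact set. By the implicit function theorem, the equation
\[
\int_{\T_{-h}\Sigma}z\,\psi\,\nu^2=0
\]
has a unique solution $h=\hh(\Sigma)$ near $\int z\nu^2/\int\nu^2$. The function $\hh$ extends smoothly to nearby surfaces and involves only a compact part of them. Let $\Xi$ be the multiple of $(\T_{\hh}(\psi\xi))^\perp$ for which the second identity below holds:
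\begin{equation}\label{gauge}
\hh(\T_h\Sigma)=\hh(\Sigma)+h,\qquad \int_\Sigma\langle\Xi,\xi\rangle=1 .
\end{equation}

Suppose that $\alpha_i=\alpha_j$, and consider the equation
\begin{equation}\label{pinned}
\vec H=\hh\,\Xi
\end{equation}
near the connections of type $(i,j,n)$. By \eqref{jump}, every solution has $\hh=L_j-L_i=0$. So it is minimal. It lies in $\Pi\times\R$ by Lemma \ref{hull}, and it has the same Euler characteristic. The solutions are therefore exactly the connections of this type with $\hh=0$. They form a compact set by Corollary \ref{compact}.

\begin{deff}
$D^n_{ij}(\lambda)$ is the degree of this set. It is zero if the set is empty.
\end{deff}

\begin{lem}\label{invariance}
\begin{enumerate}
\item Any other translation-equivariant pair $(\hh,\Xi)$ of the above kind satisfying \eqref{gauge} gives the same number.
\item $D^n_{ij}$ is constant along admissible paths.
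\item The equation $\vec H=-\hh\,\Xi$ has degree $-D^n_{ij}$.
\end{enumerate}
\end{lem}

\begin{proof}
Conditions \eqref{gauge} are preserved by convex combinations, which gives (1). Corollary \ref{compact} gives (2).

For (3), take the added terms with $b_q=\hh$, so that they are equivariant. If $\Sigma$ solves the perturbed equation with the sign $+$ and $\hh(\Sigma)=\mu$, then $\T_{-2\mu}\Sigma$ solves it with the sign $-$, and conversely. The two linearizations are $J_0-\epsilon\,\Xi\otimes d\hh$ with $\epsilon=\pm1$. Here $J_0$ is the linearization of a translation-invariant equation, so $J_0\xi^\perp=0$. The determinant of a rank one perturbation is affine in $\epsilon$, and it vanishes at $\epsilon=0$. So the two signs are opposite.
\end{proof}

\subsection{The regular hexagon}

Let $\lambda_*=(\pi/3,\pi/3,\pi/3,0)$. We do not classify the connections at $\lambda_*$. We count them by moving to very thin hexagons.

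We need the twisted Scherk surfaces of Pyo and Rodr\'iguez \cite[Section 3.1]{PR}. Let $\tau=0$ and $\alpha_1=\alpha_2$, and let $Q$ be the quadrilateral $Op_5p_0p_1$. There is a minimal graph over $Q$ with values $+\infty$ on $Op_5$ and $p_0p_1$, and $-\infty$ on $p_5p_0$ and $p_1O$. With its image under $\sigma$, it forms a properly embedded disk of total curvature $-4\pi$. Its sheets at infinity are graphs converging to the vertical planes \cite{HNST,HMR}. So it is a connection of type $(1,2,1)$.

\begin{prop}\label{regular}
$D^n_{ij}(\lambda_*)$ equals $1$ if $i\ne j$ and $n=1$. It equals $0$ in all other cases.
\end{prop}

\begin{proof}
We keep $\tau=0$.

\medskip\noindent\textbf{Case 1: $i=j$.} Decrease $\alpha_i$, keeping the other two angles equal. This path is admissible. The distance $d$ from $O$ to the side $p_{i+1}p_{i+2}$ tends to infinity. Seen from the midpoint of the segment which realizes $d$, the hexagon converges to a geodesic and $M_i$ leaves every compact set. By Lemma \ref{thin}-(1), a connection misses a whole cross-section of $\Pi\times\R$ there. The part beyond it meets only two cusps, so it is a plane. The connection is trivial by Proposition \ref{top}, and the degree is zero.

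\medskip\noindent\textbf{Case 2: $i\ne j$.} By symmetry we may take $(i,j)=(1,2)$. Decrease $\alpha_1=\alpha_2=\alpha$. This path is admissible too. As $\alpha\to0$, the hexagon converges near $O$ to the diagonal $p_0p_3$. Fix $\alpha<\pi/4$ so small that Lemma \ref{thin}-(2) applies at $O$.

A connection then meets the vertical plane through $Z$ orthogonal to $p_0p_3$ only along $Z$. So it is $S\cup\sigma S$, where $S$ is connected and has boundary $Z$. By Lemma \ref{hull} and the maximum principle, $S\setminus Z$ lies over the interior of $Q$. By the Hopf lemma, $S$ is transverse along $Z$ to the two faces of $Q\times\R$ which contain $Z$. We show that $S$ is unique up to translation, by the sliding method.

The surface $S$ divides $Q\times\R$ into two regions. Let $U$ be the closure of the lower one, which contains the faces over $Op_5$ and $p_0p_1$. Choose a compact set $K\subset S$ outside which $|A|^2+\Ric(N,N)\le-1/2$. Let $S'$ be the half of another connection from $M_1$ to $M_2$, with any value of $n$, and put
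\[
\delta(h)=\sup_{p\in S'}\dist(p,\T_hU).
\]
This function is continuous. It tends to $0$ as $h\to+\infty$, and it is positive for $h\ll0$.

Suppose that $\delta(h)$ is positive and small. The surfaces $S'$ and $\T_hS$ are asymptotic to each other, so the supremum is attained at some point $p$. Since $Q$ is convex, the nearest point $q$ of $\T_hU$ lies on $\T_hS$. It is not on $Z$, because the angle $2\alpha$ of $Q$ at $O$ is acute. The distance $f$ to $\T_hS$ is smooth near $p$, and $f|_{S'}$ has a maximum at $p$. As both surfaces are minimal,
\[
0\ge\Delta_{S'}f(p)=-\bigl(|A|^2+\Ric(N,N)\bigr)(q)\,\delta(h)+O(\delta(h)^2).
\]
Hence $q\in\T_hK$.

As $h\to+\infty$, the surface $\T_{-h}S'$ converges in $C^1$ near $K$ to the two faces contained in $U$. These meet $S$ only along $Z$, transversally. So, in a fixed neighborhood of $K$, the surface $\T_{-h}S'$ lies in $U$ for $h$ large. This excludes $q\in\T_hK$, and therefore $\delta(h)=0$ for $h$ large.

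Let $[h_*,\infty)$ be the largest half-line on which $\delta=0$. If $S'\ne\T_{h_*}S$, these two surfaces meet only along $Z$, transversally, by the maximum principle and the Hopf lemma. The same argument then gives $\delta=0$ near $h_*$, a contradiction. So $S'=\T_{h_*}S$. Every connection is thus a translate of the twisted Scherk surface.

It remains to find its sign. Taking $S'=S$ shows that $\nu\ge0$ on $S$ for the normal pointing out of $U$. So $\nu>0$ off $Z$, with nonzero conormal derivative along $Z$. A Jacobi field in $X^2$ is given on $S$ by a function $v$ vanishing on $Z$ and at infinity. For $c$ large we have $c\nu\ge v$ on $K$, and then everywhere by the maximum principle. For the least $c$ with this property, the strong maximum principle and the Hopf lemma give $v=c\nu$.

Thus $\ker J=\R\,\xi^\perp$, and $-J\ge0$ on $\sigma$-invariant fields since $\nu>0$. Pairing with $\xi^\perp$ and using \eqref{gauge} shows that $J-\epsilon\,\Xi\otimes d\hh$ is injective for every $\epsilon>0$. For small $\epsilon>0$, the simple zero eigenvalue of $GJ$ becomes positive, again by \eqref{gauge}. The solution is nondegenerate, with sign $+1$. Lemma \ref{invariance}-(2) completes the proof.
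\end{proof}

\subsection{The wall-crossing formula}

\begin{prop}\label{wall}
Fix a type $(i,j,n)$ with $n\ge1$. If $\lambda$ is close enough to $\lambda_*$ and $\alpha_i=\alpha_j$, then
\begin{equation}\label{wc}
D^n_{ij}(\lambda)=\sum(-1)^{m-1}\prod_{a=1}^mD^{n_a}_{i_{a-1}i_a}(\lambda_*).
\end{equation}
The sum runs over the chains of type $(i,j,n)$ such that $\alpha_{i_a}<\alpha_i$ at $\lambda$ for $0<a<m$.
\end{prop}

\begin{proof}
All parameters below satisfy $\alpha_i=\alpha_j$, and the spaces are identified with the one at $\lambda_*$ as in Section \ref{defdeg}.

\medskip\noindent\textbf{1. A neighborhood of a chain.}
Fix any chain of type $(i,j,n)$. Let $\K_a$ be the compact set of connections at $\lambda_*$ of type $(i_{a-1},i_a,n_a)$ with $\hh=0$. Let $\N=\N(\rho,R)$ be the set of $\sigma$-invariant surfaces $\Sigma$, asymptotic to $M_i$ and $M_j$, for which there are $S_a\in\K_a$ and heights $h_1,\dots,h_m$ such that:
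\begin{itemize}
\item the gaps $g_a=h_{a+1}-h_a$ are larger than $R$;
\item between the heights $-g_{a-1}/2-1$ and $g_a/2+1$, the surface $\T_{-h_a}\Sigma$ is a normal graph over $S_a$ of $C^{2,1/2}$ norm less than $\rho$, and this graph has $\hh=0$.
\end{itemize}
Here $g_0=g_m=\infty$. For $\rho$ small and $R$ large, the $h_a$ are smooth functions of $\Sigma$, and different chains give disjoint sets. We denote by $\Xi_a$ the field $\Xi$ of the $a$-th piece, placed at height $h_a$. We study the equations
\begin{equation}\label{multi}
\vec H=\sum_{a=1}^m\Bigl(\mu_a\Xi_a+(\T_{h_a}Y_a)^\perp\Bigr),\qquad\mu_a\in\R .
\end{equation}
Each $Y_a$ lies in the finite dimensional space of fields used to define the degree of $\K_a$. We fix $\rho$ so small that the surfaces of $\overline\N$ are small graphs deep in the cusps, and at all heights farther than a fixed distance from the $h_a$. Let $E_a$ be the excess of a solution in the $a$-th gap.

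\begin{clm}
There is $c>0$ with the following property. If $R$ is large, $\lambda$ is close to $\lambda_*$ and the $Y_a$ are small, then every solution of \eqref{multi} in $\overline\N$ satisfies the graph condition with $\rho/2$, and
\begin{equation}\label{apriori}
|\mu_a|\le1,\qquad c\le\sqrt{g_a}\,e^{g_a}E_a\le c^{-1}.
\end{equation}
\end{clm}

Indeed, take a sequence of solutions with $R\to\infty$, $\lambda\to\lambda_*$ and $Y_a\to0$. The barriers of Section 2.1 give uniform exponential decay in the cusps and away from the $h_a$. So $E_a\to0$. All the $L_l$ have the same limit, so \eqref{jump} and \eqref{gauge} give $\mu_a\to0$. By Schauder estimates, $\T_{-h_a}\Sigma$ subconverges to a minimal surface. It is a connection by Lemma \ref{hull}, and so belongs to $\K_a$. The decay makes the convergence uniform on the slabs in the definition of $\N$. Proposition \ref{attract} then bounds $\sqrt{g_a}\,e^{g_a}E_a$ from above and below. This proves the Claim.

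The same estimates show that the solutions with bounded heights $h_a$ form a compact set. Fix $R$ as in the Claim, with $R>m$, and put $\delta_a=L_i-L_{i_a}$. We take $\lambda$ so close to $\lambda_*$ that
\begin{equation}\label{delta}
|\delta_a|<c\,R^{-1/2}e^{-R}.
\end{equation}
By Proposition \ref{break}, we may also assume that every connection of type $(i,j,n)$ at $\lambda$ lies in the set $\N$ of some chain. Such a connection has $\delta_a=E_a>0$. So only the chains in \eqref{wc} occur. We fix one of them and compute its contribution.

\medskip\noindent\textbf{2. Decoupling the pieces.}
Take $Y_a=0$ and write $\varphi_a=\mu_1+\dots+\mu_a$. By \eqref{jump} and \eqref{excess}, a solution of \eqref{multi} satisfies
\begin{equation}\label{balance}
E_a=\delta_a+\varphi_a\quad(0<a<m),\qquad\varphi_m=0 .
\end{equation}
Let $T\ge2R$ be large. For $0\le\theta\le1$, we prescribe the $\mu_a$ as functions of $\Sigma$ by
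\[
\varphi_a=\theta\,(g_a-T)\quad(0<a<m),\qquad\varphi_m=h_1 .
\]
At $\theta=0$ the equation is $\vec H=h_1\Xi_m$. By Lemma \ref{invariance}-(1), its degree in $\N$ is the contribution of the chain.

For every $\theta$, a solution has $h_1=0$. It cannot have $g_a=R$, since \eqref{balance} would give $E_a\le\delta_a$, contrary to \eqref{apriori} and \eqref{delta}. If $g_a\ge T$, then $E_a\ge\delta_a>0$, and \eqref{apriori} bounds $g_a$. So the solutions stay in a compact subset of $\N$, and the degree does not depend on $\theta$.

Now take $\theta=1$. Then $|g_a-T|\le m$ by \eqref{apriori}, whatever the $\delta_a$ are. So we may move $\lambda$ to $\lambda_*$ along a segment without changing the degree.

The equation now reads $\mu=P(h-h^*)$, where $h^*_a=(a-1)T$ and $P$ is a fixed matrix. The map $\varphi\mapsto\mu$ has determinant $1$. The map $h\mapsto(h_2-h_1,\dots,h_m-h_{m-1},h_1)$ has determinant $(-1)^{m-1}$. Hence $P$ can be joined to $\operatorname{diag}((-1)^{m-1},1,\dots,1)$ through invertible matrices. Along this path $|h-h^*|$ is bounded independently of $T$, so the degree is unchanged for $T$ large. For the same reason we may turn on small fields $Y_a$. We arrive at
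\begin{equation}\label{final}
\vec H=\sum_a\Bigl(\epsilon_a(h_a-h_a^*)\,\Xi_a+(\T_{h_a}Y_a)^\perp\Bigr),\qquad\epsilon_1=(-1)^{m-1},\quad\epsilon_2=\dots=\epsilon_m=1.
\end{equation}
We choose each $Y_a$, independently of $T$, to be a small regular value for the equation
\begin{equation}\label{single}
\vec H=\epsilon_a\hh\,\Xi+(\T_\hh Y_a)^\perp
\end{equation}
near $\K_a$. This equation has finitely many solutions, all nondegenerate. By Lemma \ref{invariance}-(3), their signed number is $\epsilon_aD^{n_a}_{i_{a-1}i_a}(\lambda_*)$.

\medskip\noindent\textbf{3. Gluing.}
We show that, for $T$ large, the solutions of \eqref{final} correspond bijectively to the $m$-tuples of solutions of \eqref{single}, and that the signs multiply.

Given a tuple, translate its $a$-th member by $h_a^*$. Halfway between two consecutive pieces, both are exponentially small graphs over $M_{i_a}$, and we join them with a cutoff. The resulting embedded, $\sigma$-invariant surface $\Sigma_T$ solves \eqref{final} up to an error which tends to $0$ in $X^0$.

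The linearized operators on $\Sigma_T$ have uniformly bounded inverses. If not, since they have index zero, there are $T\to\infty$ and unit vectors $v_T\in X^2$ whose images tend to $0$. Near the $a$-th piece, $v_T$ subconverges to a bounded solution of the linearization of \eqref{single}. This solution decays at infinity by the maximum principle, so it vanishes by nondegeneracy. Around points which diverge from all the pieces, $v_T$ subconverges to a bounded solution of $\Delta v=v$ on a plane, which also vanishes. Hence $v_T\to0$ uniformly, and Schauder estimates give a contradiction.

By the inverse function theorem, there is exactly one solution in a ball of fixed radius about $\Sigma_T$. It is nondegenerate, and its distance to $\Sigma_T$ tends to $0$. Conversely, as in the Claim, any sequence of solutions of \eqref{final} with $T\to\infty$ subconverges uniformly, piece by piece, to a tuple of solutions of \eqref{single}. This gives the bijection.

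Up to an error of arbitrarily small norm, the linearization at a glued solution is $\Delta-1+\sum_aB_a$, where $B_a$ involves only a fixed compact part of the $a$-th piece. The Leray--Schauder index is unchanged when the two factors of the compact part are interchanged. So the index of $I+G\sum B_a$ equals that of the block operator
\[
(f_a)_a\longmapsto\Bigl(f_a+B_aG\sum_bf_b\Bigr)_a,
\]
where $f_a$ is supported in the $a$-th compact part. The kernel of $G$ decays exponentially. As $T\to\infty$, the off-diagonal blocks therefore tend to $0$, and the diagonal blocks tend to the corresponding operators of the pieces. So the signs multiply.

The degree of \eqref{final} is thus $(-1)^{m-1}\prod_aD^{n_a}_{i_{a-1}i_a}(\lambda_*)$. Summing over the chains proves \eqref{wc}.
\end{proof}

\section{Minimal surfaces of every genus}

\begin{proof}[\bf Proof of Theorem \ref{count}]
Along the segment from $\lambda$ to $\lambda_*$, the differences $\alpha_l-\alpha_i$ keep their signs until $\lambda_*$ is reached. So $\lambda$ is joined by an admissible path to a parameter arbitrarily close to $\lambda_*$, at which the angles are in the same order. By Lemma \ref{invariance}-(2), formula \eqref{wc} holds at $\lambda$.

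By Proposition \ref{regular}, a chain contributes only if all its $n_a$ equal $1$ and its consecutive indices are distinct. In that case $m=n$, and the contribution is $(-1)^{n-1}$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main}]
a) Take $i=j=0$ and $n=g+2$. The sequences in Theorem \ref{count} begin and end with $0$, and alternate between $1$ and $2$ in between. There are exactly two of them:
\[
0,1,2,1,\dots,0\qquad\text{and}\qquad0,2,1,2,\dots,0 .
\]
Hence $D^{g+2}_{00}(\lambda)=2(-1)^{g+1}\ne0$, and there is a connection of type $(0,0,g+2)$. By Proposition \ref{top}, it is connected and has genus $g$, three ends and total curvature $-4\pi(g+2)$. It contains $Z$, and its ends converge exponentially to the planes of $M_0$ by \eqref{decay} and \eqref{cusp}.

b) Take $(i,j,n)=(1,2,2)$. The only sequence is $1,0,2$, so $D^2_{12}(\lambda)=-1$. By Proposition \ref{top}, a connection of this type has genus one, one end and total curvature $-8\pi$.
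\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{equal}]
Place $O$ at the point where the middle geodesic meets the common perpendicular. The three planes then form $M_0$ for a hexagon with $\alpha_1=\alpha_2$ and $\sin(\alpha_0/2)=1/\cosh d$. The condition $\alpha_0>\alpha_1$ means $\alpha_0>\pi/3$, that is, $\cosh d<2$. This is equivalent to $d<\ln(2+\sqrt3)$.
\end{proof}

\end{document}
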